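\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{dummy}{anything}[section]
\newtheorem{theorem}[dummy]{Theorem}
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{proposition}[dummy]{Proposition}
\newtheorem{corollary}[dummy]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{nonum}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[dummy]{Definition}
\newtheorem{remark}[dummy]{Remark}
\newtheorem*{question}{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\bL}{\mathbb L}
\newcommand{\bS}{\mathbb S}
\newcommand{\cE}{\mathcal E}
\newcommand{\La}{\Lambda}
\newcommand{\bd}{\partial}
\newcommand{\wM}{\widetilde M}
\newcommand{\sr}{\mathfrak{sr}}
\newcommand{\bsum}{\mathbin{\natural}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\ks}{ks}
\DeclareMathOperator{\Wh}{Wh}
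\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title[Stabilizing homotopy equivalent $4$-manifolds]
{Upper and lower bounds for stabilizing homotopy equivalent $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Homotopy equivalent closed, oriented $4$-manifolds with equal Kirby--Siebenmann invariants are $s$-cobordant, provided that their fundamental group satisfies the Farrell--Jones conjectures and has cohomological dimension at most four. This fails in dimension five. Moreover, for every $r$ there are closed, smooth, spin $4$-manifolds which are homotopy equivalent and stably diffeomorphic, but are not even topologically $h$-cobordant after connected sum with $r$ copies of $S^2\times S^2$.
\end{abstract}
\maketitle

\section{Introduction}

Wall \cite{Wall} proved that homotopy equivalent closed, smooth, simply connected $4$-manifolds are $h$-cobordant, and hence stably diffeomorphic. Davis \cite{Davis} extended the stable statement to torsion-free fundamental groups satisfying the Farrell--Jones conjectures. Hambleton then introduced a stable range $\sr(\pi)$ to bound the number of stabilizations. We write $M_r:=M\# r(S^2\times S^2)$. The properties (W-AA) below are recalled in Section \ref{sec:assembly}.

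\begin{nonum}[Hambleton {\cite[Theorem A]{Ham}}]
Suppose that $\pi$ has type $F$ and properties \textup{(W-AA)}. If two closed, smooth, spin $4$-manifolds $M$ and $N$ with fundamental group $\pi$ are oriented homotopy equivalent, then $M_r$ and $N_r$ are $s$-cobordant for all $r\geq \sr(\pi)$.
\end{nonum}

The estimates in \cite{Ham} are $\sr(\pi)\leq 6$ for right-angled Artin groups of dimension at most four, and $\sr(\pi)\leq 2d(\pi)$ for $3$-manifold groups with $d(\pi)$ generators. Topologically, no stabilization is needed for $2$-dimensional groups \cite{HKT}, or for $4$-dimensional Poincar\'e duality groups when the classifying map has degree $\pm1$ \cite{KL}. For torsion-free $3$-manifold groups, Hillman, Kasprowski, Powell and Ray \cite{HKPR} bound the number of $s$-cobordism classes in a homotopy type. In the solvable case they leave at most two homeomorphism types for each value of the Kirby--Siebenmann invariant $\ks$.

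\begin{question}
Under these assembly conditions, is stabilization ever necessary? If so, does some number of stabilizations work for all fundamental groups?
\end{question}

We answer both parts. The upper bound uses a \emph{reduced} stable range $\sr_\bullet(\pi)\leq \sr(\pi)$, given in Definition \ref{def:sr}. It vanishes for groups with properties (W-AA) and $\cd\pi\leq 4$.

\begin{thma}
Let $\pi$ be a finitely presented group such that $\Wh(\pi)=0$ and the assembly map $A_4^\bullet(\pi)$ is injective. Let $M$ and $N$ be closed, oriented, topological $4$-manifolds with fundamental group $\pi$, which are oriented homotopy equivalent and have $\ks(M)=\ks(N)$. Then $M_r$ and $N_r$ are $s$-cobordant for all $r\geq\sr_\bullet(\pi)$. If $M$ and $N$ are smooth and also $r\geq1$, there is a smooth $s$-cobordism.

In particular, if $\pi$ has properties \textup{(W-AA)} and $\cd\pi\leq4$, then $M$ and $N$ are topologically $s$-cobordant.
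\end{thma}

Thus the bounds $6$ and $2d(\pi)$ become $0$ topologically and $1$ smoothly, and the spin hypothesis is removed (see also Remark \ref{rem:smooth}). The next statement strengthens \cite[Theorem B]{Ham} and removes the two-fold ambiguity in \cite{HKPR}.

\begin{corollary}\label{cor:three}
Let $\pi$ be the fundamental group of a closed, orientable $3$-manifold, and suppose that $\pi$ is torsion-free. Closed, oriented $4$-manifolds with fundamental group $\pi$ are classified up to $s$-cobordism by the quadratic $2$-type and $\ks$. If $\pi$ is solvable, these invariants classify them up to homeomorphism.
\end{corollary}

Our second result shows that the condition $\cd\pi\leq4$ is sharp, and that there is no universal bound.

\begin{thmb}
Let $(d,r)=(5,0)$, or let $(d,r)=(4k+2,2k)$ with $k\geq2$. For each $m\geq2$ there is a group $\pi$ of type $F$, with $\cd\pi=d$ and satisfying the Farrell--Jones conjectures, and there are closed, smooth, spin $4$-manifolds $N^1,\dots,N^m$ with fundamental group $\pi$, such that
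\begin{enumerate}
\item the $N^i$ are pairwise oriented simple homotopy equivalent and stably diffeomorphic;
\item no two of the manifolds $N^i\# r(S^2\times S^2)$ are topologically $h$-cobordant. In particular, no two are homeomorphic.
\end{enumerate}
\end{thmb}

For finite fundamental groups, one stabilization always suffices for homeomorphism \cite[Theorem B]{HK}. The recent infinite family of stably diffeomorphic manifolds of Hofmann and Nicholson \cite{HN} also becomes diffeomorphic after one stabilization. We know of no earlier closed, oriented examples which are stably homeomorphic and need an unbounded number.

\medskip
Pinch maps are used in \cite{KT,KL,Ham} to change normal invariants. The new point in Theorem A is that pinch maps with \emph{trivial} normal invariant realize the obstructions coming from $H_3(\pi;\Z/2)$. The relative homology description of the structure set which reveals this is familiar in high dimensions (compare \cite{KrL}).

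For Theorem B, we arrange that the intersection form on $\pi_2(M)$ is negative semi-definite. The self-equivalences of $M_r$ then have only $r$ positive directions to act on, and this limits their higher signatures. The detecting invariant is a version of Weinberger's higher $\rho$-invariant \cite{Wein}, computed with Lusztig's families of flat line bundles \cite{Lus}. We first work with manifolds with boundary, and then close them up by relative hyperbolization \cite{CD,DJW,Bel}. The reflection trick plays a similar role in \cite{DHHRS}.

\medskip\noindent
{\bf Notation}: Manifolds are connected, $\La:=\Z[\pi]$, and modules are right modules. Homology has integer coefficients unless others are shown.

\section{Assembly maps and pinch maps}\label{sec:assembly}

Let $\bL$ be the periodic quadratic $L$-spectrum of $\Z$, and let $\bL_\bullet$ be the cover with homotopy groups in positive degrees and zeroth space $G/TOP$. There are assembly maps
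$$A_n(\pi)\colon H_n(\pi;\bL)\to L_n(\La),\qquad A^\bullet_n(\pi)\colon H_n(\pi;\bL_\bullet)\to L_n(\La).$$
Properties (W-AA) require that $\Wh(\pi)=0$, that $A_5(\pi)$ be onto, and that $A_4^\bullet(\pi)$ be injective. They hold for torsion-free groups satisfying the Farrell--Jones conjectures \cite[\S3]{Ham}. All the groups in this paper have $\Wh=0$, so we omit decorations.

For a connected CW complex $K$, Ranicki's structure group $\bS_5(K)$ is the fifth homotopy group of the cofibre of assembly. It lies in a natural exact sequence
$$H_5(K;\bL_\bullet)\to L_5(\Z[\pi_1K])\xrightarrow{\ \bd\ }\bS_5(K)\to H_4(K;\bL_\bullet)\to L_4(\Z[\pi_1K]).$$
Let $g\colon V'\to V$ be a homotopy equivalence of compact, oriented $4$-manifolds which is a homeomorphism on the boundary. Its \emph{structure invariant} $s(g)\in\bS_5(V)$ is defined in \cite[\S18]{Ran92}, and has the following properties.
\begin{itemize}
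\item[(S1)] The image of $s(g)$ in $H_4(V;\bL_\bullet)=[V/\bd V,G/TOP]=\Z\oplus H_2(V;\Z/2)$ is the normal invariant of $g$.
\item[(S2)] If a normal cobordism from $g$ to $g'$ has surgery obstruction $x$, then $s(g')-s(g)=\bd x$.
\item[(S3)] If $V\subset M$ has codimension zero and $g$ is extended by the identity, then the structure invariant of the extension is the image of $s(g)$ in $\bS_5(M)$.
\end{itemize}
These properties hold in all dimensions. We do not use the bijectivity of $s$, which needs dimension at least five.

\begin{lemma}\label{lem:inj}
Let $g\colon N\to M$ and $g'\colon N'\to M$ be homotopy equivalences of closed, oriented $4$-manifolds, with $\Wh(\pi_1M)=0$. If $s(g)=s(g')$, then $N$ and $N'$ are $s$-cobordant.
\end{lemma}
\begin{proof}
By (S1) there is a normal cobordism from $g$ to $g'$. By (S2) its obstruction comes from $H_5(M;\bL_\bullet)$, which is the group of normal invariants of $M\times I$ relative to the boundary. We can therefore make the obstruction zero by changing the cobordism in a collar. Five-dimensional surgery now gives an $s$-cobordism.
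\end{proof}

\begin{lemma}\label{lem:p}
There is a natural homomorphism $p\colon\pi_2(K)\to\bS_5(K)$ whose image is the kernel of $\bS_5(K)\to\bS_5(B\pi_1K)$. The image of $p(\alpha)$ in $H_4(K;\bL_\bullet)$ is $(0,[\alpha])$, where $[\alpha]\in H_2(K;\Z/2)$ is the Hurewicz class.
\end{lemma}
\begin{proof}
Put $\pi=\pi_1K$. Comparing the two assembly maps gives an exact sequence
$$H_5(B\pi,K;\bL_\bullet)\to\bS_5(K)\to\bS_5(B\pi).$$
The pair $(B\pi,K)$ is $2$-connected, and the first non-zero homotopy group of $\bL_\bullet$ is $\Z/2$ in degree two. Hence
$$H_5(B\pi,K;\bL_\bullet)=H_3(B\pi,K;\Z/2)=\pi_2(K)\otimes_\La\Z/2,$$
and this defines $p$. The last claim follows by naturality from the case $K=S^2$.
\end{proof}

Let $V$ be a compact, oriented $4$-manifold and $\alpha\in\pi_2(V)$. The \emph{pinch map} $f_\alpha$ is the self-equivalence
$$V\to V\vee S^4\xrightarrow{\id\vee\eta^2}V\vee S^2\xrightarrow{\id\vee\alpha}V.$$
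It is the identity on $\bd V$ and on $\pi_1$. If $w_2(\alpha)=0$, its normal invariant is $(0,[\alpha])$, by \cite[Theorem 5.1]{CH} and \cite[Theorem 18]{KT}. (The bounded case follows from the closed case by doubling.) We refine this formula to one for the structure invariant.

\begin{proposition}\label{prop:pinch}
If $M$ is a closed, oriented $4$-manifold and $\alpha\in\pi_2(M)$ has $w_2(\alpha)=0$, then $s(f_\alpha)=p(\alpha)$ in $\bS_5(M)$.
\end{proposition}
\begin{proof}
The complement of a point in $M$ is smoothable \cite[\S8.2]{FQ}. So we can represent $\alpha$ by a generically immersed sphere, with a regular neighbourhood $V$, and form the pinch map inside $V$. The group $\pi_1V$ is free, so $H_5(V;\bL_\bullet)\to L_5(\Z[\pi_1V])$ is onto \cite{Cap}. Hence $\bS_5(V)\to H_4(V;\bL_\bullet)$ is injective. The elements $s(f_\alpha|_V)$ and $p(\alpha)$ of $\bS_5(V)$ both map to $(0,[\alpha])$, so they are equal. Now apply (S3) and the naturality of $p$.
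\end{proof}

\section{A reduced stable range}\label{sec:range}

Recall that $L_5(\La)$ is a quotient of the union of the special unitary groups $SU_r(\La)$ of the hyperbolic forms $H(\La^r)$.

\begin{definition}\label{def:sr}
The \emph{reduced stable range} $\sr_\bullet(\pi)$ is the least $r\geq0$ such that $SU_r(\La)$ maps onto the cokernel of $A_5^\bullet(\pi)$. It is $\infty$ if there is no such $r$.
\end{definition}

The domain of $A_5^\bullet(\pi)$ is $H_1(\pi)\oplus H_3(\pi;\Z/2)$. In the definition of $\sr(\pi)$, only the first summand is factored out \cite[Definition 4.1]{Ham}. Therefore $\sr_\bullet(\pi)\leq\sr(\pi)<\infty$ for groups of type $F$ with properties (W-AA).

\begin{lemma}\label{lem:four}
If $A_5(\pi)$ is onto and $\cd\pi\leq4$, then $\sr_\bullet(\pi)=0$.
\end{lemma}
\begin{proof}
The spectrum $\bL/\bL_\bullet$ has homotopy only in degrees $\leq0$, so $H_5(\pi;\bL/\bL_\bullet)=0$. Hence $H_5(\pi;\bL_\bullet)\to H_5(\pi;\bL)$ is onto, and so is $A_5^\bullet(\pi)$.
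\end{proof}

\begin{proof}[The proof of Theorem A]
Let $r\geq\sr_\bullet(\pi)$ and choose an oriented homotopy equivalence $g\colon N_r\to M_r$. Since $A_4^\bullet(\pi)$ is injective, $\bS_5(B\pi)$ is the cokernel of $A_5^\bullet(\pi)$. By Lemma \ref{lem:p}, we can write
$$s(g)=\bd[\gamma]+p(\alpha),\qquad\gamma\in SU_r(\La),\quad\alpha\in\pi_2(M_r).$$
The normal invariant of $g$ is then $(0,[\alpha])$. For a homotopy equivalence, the change in $\ks$ is the mod $2$ self-intersection of this class (see \cite{KT}). Thus $w_2(\alpha)=\ks(N)-\ks(M)=0$.

By Cappell and Shaneson \cite[Theorem 3.1]{CS}, there is a normal cobordism with obstruction $[\gamma]$ from the identity of $M_r$ to a self-equivalence $f'$ of $M_r$. (This is the stabilization step of \cite{Ham}. For $r=0$ we take $f'=\id$.) Composing with $f_\alpha$ gives a normal cobordism from $f_\alpha$ to $f_\alpha f'$ with the same obstruction. Proposition \ref{prop:pinch} and (S2) give $s(f_\alpha f')=s(g)$. By Lemma \ref{lem:inj}, there is an $s$-cobordism $W$ from $M_r$ to $N_r$.

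Suppose now that $M$ and $N$ are smooth and $r\geq1$. The only obstruction to extending the smooth structure over $W$ lies in $H^4(W,\bd W;\Z/2)\cong H^3(M_r;\Z/2)$. By Galvin \cite[Theorem 1.1]{Gal}, every class in this group is the Casson--Sullivan invariant of a self-homeomorphism of $M_r$. Attaching the mapping cylinder of such a homeomorphism to $W$ removes the obstruction.

The final assertion follows from Lemma \ref{lem:four}.
\end{proof}

\begin{proof}[The proof of Corollary \ref{cor:three}]
We have $\cd\pi\leq3$, and $\pi$ satisfies the Farrell--Jones conjectures \cite{BFL}. Every isomorphism of quadratic $2$-types is realized by an oriented homotopy equivalence \cite[Theorem 1.4]{HKPR}, so Theorem A applies. For solvable $\pi$, we can use the $s$-cobordism theorem \cite[Theorem 7.1A]{FQ}.
\end{proof}

\begin{remark}\label{rem:smooth}
The statement in \cite{Ham} asserts a smooth $s$-cobordism even when $r=\sr(\pi)=0$, and we do not recover that case. The inertial normal cobordisms used there to realize $H_1(\pi)$ are in general only topological. For $\pi=\Z$, the smooth assertion with $r=0$ would imply that every smooth homotopy $S^1\times S^3$ has trivial Rochlin invariant. As far as we know, this is open.
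\end{remark}

\section{A higher signature invariant}\label{sec:signature}

The rest of the paper is devoted to Theorem B. Put $G=\Z^d$. We treat the two cases together, with the following notation.
\begin{itemize}
\item[(I)] $G=\Z^5$, $n=5$, $r=0$, and $T$ is the torus of unitary characters of $G$.
\item[(II)] $G=\Z^n\times\Z$, $n=4k+1\geq9$, $r=2k$, and $T$ is the torus of unitary characters taking the value $-1$ on the last generator.
\end{itemize}
In both cases $\dim T=n$. Evaluation gives maps of rings with involution
$$\Z[G]\to A_0:=\C[\Z^n]\subset A:=C(T),$$
where $C(T)$ is the ring of continuous complex functions.

We use the symmetric $L$-groups and the symmetric signature $\sigma$ of \cite{Ran80}, with projective modules allowed, and the analytic signature $\sign\colon L^5(A)\to K^1(T)$ (see \cite{HR}). Two standard properties of $\sign$ are needed.

First, let $a$ be an isometry of a non-singular hermitian vector bundle $F$ over $T$, and split $F=F_+\oplus F_-$ into definite parts. Then $a$ is homotopic through isometries to a sum $a_+\oplus a_-$, and the class of $a$ in $L^5(A)$ has
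\begin{equation}\label{eq:sign}
\sign[a]=\pm([a_+]-[a_-]).
\end{equation}
Second, on closed manifolds $\sign\circ\,\sigma$ is rationally the index of the family of twisted signature operators, up to a power of $2$.

Let $\ell\colon L^5(\Z[G])\to\Q$ evaluate the Chern character of $\sign$ on $[T]$. By periodicity, $\ell$ is also defined on $L^n(\Z[G])$. By Lusztig's calculation \cite{Lus}, it is non-zero on the symmetric signature of the torus $B\Z^n$. We rescale $\ell$ to make this value $1$. Multiplying the torus by the $E_8$ form gives an element
$$x\in L_n(\Z[G])=L_5(\Z[G])\quad\text{with}\quad\ell(\operatorname{sym}x)\neq0,$$
where $\operatorname{sym}$ is the symmetrization map.

For an oriented $5$-dimensional Poincar\'e complex $E$ over $BG$, define
$$\rho(E)=\ell(\sigma(E))-\deg(E\to BG)\ \text{ in case (I)},\qquad\rho(E)=\ell(\sigma(E))\ \text{ in case (II)}.$$
This is a Poincar\'e bordism invariant.

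\begin{lemma}\label{lem:closed}
If $E$ is a closed topological manifold, then $\rho(E)=0$.
\end{lemma}
\begin{proof}
The rational bordism group of $BG$ is spanned by coordinate $5$-tori and by products of coordinate circles with $\C P^2$. If the reference map factors through a subgroup of rank less than $n$, then the signature class is pulled back from a torus of dimension less than $n$, and $\ell$ vanishes. The only other generator is $BG$ itself in case (I), where $\rho=1-1=0$.
\end{proof}

Let $g\colon N\to M$ be a homotopy equivalence of closed $4$-manifolds with $\ks=0$, where $M$ is oriented, and let $c\colon M\to BG$ be a map. Orient $N$ so that $g$ has degree one. Signature, $\ks$ and the fundamental class detect $\Omega_4^{STOP}(BG)$, so there is an oriented bordism $W$ from $(M,c)$ to $(N,cg)$. Joining the ends of $W$ by the mapping cylinder of $g$ gives a Poincar\'e complex $E_g$ over $BG$. We set
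$$\delta_c(g):=\rho(E_g).$$

\begin{lemma}\label{lem:delta}
The number $\delta_c(g)$ is independent of $W$, and has these properties.
\begin{enumerate}
\item $\delta_c(gg')=\delta_c(g)+\delta_{cg}(g')$, where orientations are pulled back from $M$.
\item If $g$ is induced by an $h$-cobordism, then $\delta_c(g)=0$.
\item If there is a normal cobordism from $\id_M$ to $g$ with obstruction $y$, then $\delta_c(g)=\ell(\operatorname{sym}c_*y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
A different choice $W'$ changes the bordism class of $E_g$ by the closed manifold $W'\cup-W$, so Lemma \ref{lem:closed} gives independence. Stacking bordisms shows that $E_{gg'}$ is bordant to $E_g\sqcup E_{g'}$, which proves (1). In (2), we can take $E_g\simeq M\times S^1$. In (3), there is a degree one normal map $E_g\to M\times S^1$ with obstruction $y$. Its symmetrization is the difference of the symmetric signatures \cite{Ran80}, and the degrees over $BG$ agree.
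\end{proof}

If $f$ is an orientation-preserving self-equivalence of $M$ inducing the identity on $\pi_1$, we can take $E_f$ to be its mapping torus. Its signature is computed by the next lemma.

\begin{lemma}\label{lem:torus}
Let $f$ be a self-equivalence of a $4$-dimensional symmetric Poincar\'e complex $C$ over $A$. The class $t(f)\in L^5(A)$ of the algebraic mapping torus depends only on the chain homotopy class of $f$. It is additive for orthogonal sums, and $t(\id)=0$. If $C$ is a module in degree two, then $t(f)$ is the class of the isometry $f$.
\end{lemma}
\begin{proof}
The mapping torus $(D,\phi)$ depends on $f$ and on a homotopy between the symmetric structure of $C$ and its image under $f$. We must show that this second choice is immaterial. Changing it replaces $\phi$ by $\phi+i\chi i^*$, where $i\colon C\to D$ is the inclusion and $\chi$ is a $5$-dimensional symmetric structure on $C$. The map $i^*\phi^{-1}$ is the projection $D\to C[1]$, so $i^*\phi^{-1}i\simeq0$. Hence $1+\frac12i\chi i^*\phi^{-1}$ is an equivalence taking $\phi$ to $\phi+i\chi i^*$. This suffices, because $\frac12\in A$. For $f=\id$ we may use the product $C\times S^1$, which bounds. The other statements follow from the construction.
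\end{proof}

\section{Smoothing by boundary connected sum}\label{sec:smoothing}

Topological surgery will provide manifolds which need not be smoothable. Stabilization would make them smoothable, but it would also add positive directions to the intersection form. We instead add a manifold with zero intersection form. The construction uses Casson's finger moves \cite{Cas}.

\begin{proposition}\label{prop:smooth}
Let $V$ be a compact, oriented, topological $4$-manifold with connected, non-empty boundary and $\ks(V)=0$. There is a smooth decomposition $S=X\cup Z$ of a connected sum $S$ of copies of $S^2\times S^2$, along a connected $3$-manifold, such that
\begin{enumerate}
\item $X$ is simply connected;
\item $H_2(\bd X)\to H_2(X)$ is an isomorphism, and $H_2(\bd X)\to H_2(Z)$ is zero;
\item $V\bsum X$ is smoothable.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose a non-empty connected sum $S$ such that $V\#S$ is smoothable \cite[\S8.6]{FQ}. The open subset $S-D^4$ inherits a smooth structure, which may be exotic. In this structure, represent the standard basis of $H_2(S)$ by generically immersed spheres with trivial normal bundles and connected union. These classes have algebraic duals, so the complement of the spheres has $H_1=0$. After finger moves it is simply connected \cite{Cas}. Let $Z$ be a regular neighbourhood of the spheres, and let $X'$ be the complement of its interior in the topological manifold $S$.

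The manifold $Z$ is a plumbing, determined by the signed graph of double points. The same graph arises by doing finger moves on the standard spheres in the standard smooth $S$. This gives a second embedding of $Z$, with smooth complement $X$. Finger moves only add relations to the fundamental group of the complement, so $X$ is simply connected.

We can assume that the two embeddings induce the same spin structure on $Z$. Indeed, $H^1(Z;\Z/2)$ is generated by the duals of the solid tori $S^1\times D^2$ lying over small circles around the double points. Rotating the $D^2$ factor once across a collar of such a solid torus is a diffeomorphism of $Z$, and it changes the spin structure by the dual class.

For both embeddings, $H_2(Z)\to H_2(S)$ is an isomorphism. Since the form on $H_2(Z)$ is unimodular, $H_2(\bd Z)\to H_2(Z)$ is zero. The groups $H_2(X)$ and $H_2(X')$ are orthogonal to $H_2(Z)$, so they map to zero in $H_2(S)$ and have zero intersection forms. The exact sequences of the pairs show that $H_2(\bd Z)$ maps isomorphically to both. This proves (1) and (2).

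The closed manifold $X'\cup-X$ is simply connected and spin. By the Mayer--Vietoris sequence, $H_2(\bd Z)$ is a lagrangian summand of its intersection form. Choose a complementary lagrangian. By Freedman's classification \cite[\S10.1]{FQ}, the manifold $X'\cup-X$ bounds a boundary connected sum of copies of $S^2\times D^3$ in which precisely this complement dies. The $5$-manifold is a simply connected $h$-cobordism from $X'$ to $X$ relative to the boundary, and hence a product \cite[Theorem 7.1A]{FQ}.

It follows that $V\#X\cong V\#X'=(V\#S)-\operatorname{int}Z$ is smoothable. Finally, $V\bsum X$ is obtained from $V\#X$ by removing a $1$-handle joining the two boundary components. This handle can be made smooth by an isotopy \cite[\S8.1]{FQ}.
\end{proof}

Conditions (1) and (2) are preserved by boundary connected sums. Therefore one decomposition $X\cup Z$ serves for any finite collection of manifolds $V$.

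\section{Closed manifolds with a semi-definite form}\label{sec:closed}

Choose a smooth, spin $4$-dimensional handlebody $U_0$ with $\pi_1(U_0)=G$ and no handles of index above two. Let $b$ be the number of $2$-handles. Then $P:=\pi_2(U_0)$ is the module of cellular $2$-cycles in $\Z[G]^b$. Intersecting the $2$-cells of the spine with a generic push-off gives a $b\times b$ matrix $\lambda$ over $\Z[G]$. The intersection number of cycles $v$ and $w$, with any coefficients, is $v^*\lambda w$.

Lowering every framing by the same even integer subtracts that multiple of the identity from $\lambda$, and keeps $U_0$ spin. We may therefore assume that
\begin{equation}\label{eq:definite}
\operatorname{Re}\langle\lambda v,v\rangle\leq-3\|v\|^2
\end{equation}
for all $v\in\mathcal H^b$ and every unitary representation $\mathcal H$ of $G$.

The group $G$ is good, so Wall realization is available \cite[Theorem 11.3A]{FQ}. For $0\leq j\leq2m-2$, it gives a homotopy equivalence $V^j\to U_0$ which is the identity on the boundary, and a normal cobordism to it from $\id_{U_0}$ with obstruction $jx$. Each $V^j$ is spin and has $\ks(V^j)=0$. Choose $S=X\cup Z$ as in Proposition \ref{prop:smooth} for all the $V^j$ at once, and put
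$$U=U_0\bsum X,\qquad K=(-U_0)\bsum Z,\qquad Y=\bd U=-\bd K.$$
Then $U\cup_YK$ is the connected sum of $S$ with the double of $U_0$. It is spin. It has a map to $BG$ which collapses $S$ and induces the identity on $G=\pi_1(U)$.

We replace $K$ by its relative strict hyperbolization.

\begin{theorem}[\cite{CD,DJW,Bel,BRR}]\label{thm:hyp}
Let $K$ be a compact, smooth, spin $4$-manifold with connected boundary $Y$. There is a compact smooth manifold $R$ with boundary $Y$, and a map $h\colon R\to K$ restricting to the identity on $Y$, with these properties.
\begin{enumerate}
\item The space $R\cup\operatorname{cone}(Y)$ is a finite, piecewise hyperbolic, locally $CAT(-1)$ complex, with the cone point as a vertex.
\item The given spin structure on $Y$ extends over $R$.
\end{enumerate}
\end{theorem}

The construction and (1) are described in \cite[\S\S2, 4]{Bel}. For (2), the manifold $R$ has trivial normal bundle in the product of $K$ with the hyperbolizing pieces \cite[\S4, (C2)]{Bel}. Gromov's piece is parallelizable, and by Bustamante, Reyes and Riolo \cite{BRR} the Charney--Davis piece can be chosen stably parallelizable. So $R$ inherits a spin structure. Near $Y$, it is the graph of a map into contractible neighbourhoods of vertices of the pieces, so the spin structure on $Y$ is unchanged.

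Now define closed, smooth, spin manifolds
$$M=U\cup_YR,\qquad M^j=(V^j\bsum X)\cup_YR.$$
The homotopy equivalences $V^j\to U_0$ extend by the identity to homotopy equivalences $g_j\colon M^j_r\to M_r$. Put $\pi=\pi_1(M)$. The map $\id\cup h$ gives $c\colon M\to BG$, and the induced map $\pi\to G$ is a retraction onto $\pi_1(U)$.

\begin{proposition}\label{prop:group}
The group $\pi$ has type $F$ and $\cd\pi=d$. It is hyperbolic relative to $G$, it satisfies the Farrell--Jones conjectures, and $\Out(\pi)$ is finite.
\end{proposition}
\begin{proof}
The preimage of $U$ in $\wM$ is a disjoint union of copies of $\widetilde U$. Each copy has connected boundary, because $\pi_1(Y)\to G$ is onto. Let $\Sigma$ be obtained by replacing each copy with the cone on its boundary. Then $\Sigma$ is a simply connected, piecewise hyperbolic complex with finitely many shapes of cells. Its links cover the $CAT(1)$ links of $R\cup\operatorname{cone}(Y)$, so they are $CAT(1)$. Hence $\Sigma$ is $CAT(-1)$, and in particular contractible \cite[Chap.~II.5]{BH}.

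The group $\pi$ acts cocompactly on $\Sigma$, and freely away from the cone points. These form one orbit, with stabilizer $G$. Fixed sets are convex, so a non-trivial element fixes at most one point. Thus $G$ is malnormal in $\pi$.

The universal cover of $R\cup_YBG$ is homotopy equivalent to $\Sigma$, so this space is a finite $B\pi$ of dimension $d$. Since $G\subset\pi$, we have $\cd\pi=d$. For any coefficients, excision gives
\begin{equation}\label{eq:excision}
H_*(M,U;-)\cong H_*(R,Y;-)\cong H_*(\pi,G;-).
\end{equation}
In particular $H_4(\pi,G)=\Z$, and so $\pi\neq G$.

The $1$-skeleton of $\Sigma$ is a hyperbolic graph with finitely many orbits of edges and trivial edge stabilizers. By Bowditch's definition \cite{Bow}, relative hyperbolicity follows if each edge lies in only finitely many circuits of a given length. Suppose that such a circuit enters a vertex $v$ along $e$ and leaves along $e'$. The rest of the circuit avoids a ball of fixed radius about $v$. Radial projection therefore joins $e$ to $e'$ by a path of bounded length in the link of $v$. The link is locally finite, so for each $e$ there are finitely many possible $e'$. Induction along the circuit proves the claim. The Farrell--Jones conjectures pass from $G$ to $\pi$ by Bartels \cite{Bar}.

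A non-elementary relatively hyperbolic group with slender parabolic subgroups and infinite outer automorphism group splits over a slender subgroup \cite{BS}. (A group is \emph{slender} if all its subgroups are finitely generated.) Suppose that $\pi$ splits over a slender subgroup $H$. The Bass--Serre tree gives a non-zero class in
$$H^1(\pi;\Z[\pi/H])\cong H_3(M;\Z[\pi/H]).$$
As $H$ contains no non-abelian free group, it is parabolic or cyclic \cite{Tuk}. So either $H$ fixes a point of $\Sigma$, and $\Sigma/H$ is contractible, or $H\cong\Z$ acts freely, and $\Sigma/H\simeq S^1$. In both cases
$$H_3(M,U;\Z[\pi/H])=H_3(\Sigma/H)=0.$$
Since $U\simeq U_0\vee X$ is homotopy equivalent to a $2$-complex, we get $H_3(M;\Z[\pi/H])=0$. This contradiction shows that $\Out(\pi)$ is finite.
\end{proof}

Put $P_\La=P\otimes_{\Z[G]}\La\subset\La^b$ and $J=H_2(X)\otimes_\Z\La$. Note that $J$ is free.

\begin{proposition}\label{prop:pitwo}
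The manifold $M$ has the following properties.
\begin{enumerate}
\item $H_i(\wM)=0$ for $i\geq3$, and $\pi_2(M)=P_\La\oplus J$. The intersection form is given by $\lambda$ on $P_\La$, and its radical is $J$.
\item The map $J\to H_2(M;\Z[G])$ induced by $c$ is zero.
\item The map $H_2(U;P_\La)\to H_2(M;P_\La)$ is onto.
\end{enumerate}
\end{proposition}
\begin{proof}
Since $\Sigma$ is contractible, excision gives $H_i(M,U;\La)=0$ for $i\geq2$. Hence $H_i(\wM)=H_i(\widetilde U)\otimes_{\Z[G]}\La$ for $i\geq2$. Distinct lifts of $U$ are disjoint, so the form is induced from that of $U$. It is zero on $J$, and definite on $P_\La$ by \eqref{eq:definite}. This proves (1).

By Proposition \ref{prop:smooth}(2), each element of $H_2(X)$ comes from a class in $H_2(Y;\Z[G])$ which dies in $K$. The map $h$ has degree one, so
$$H_3(R,Y;\Z[G])\to H_3(K,Y;\Z[G])$$
is onto. Hence the class also dies in $R$, which proves (2).

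Since $G$ is malnormal, the restriction of $P_\La$ to $G$ is the sum of $P$ and a module induced from the trivial group. By Shapiro's lemma, $H_i(G;P_\La)\to H_i(\pi;P_\La)$ is an isomorphism for $i\geq1$. Thus $H_2(\pi,G;P_\La)=0$, and (3) follows from \eqref{eq:excision}.
\end{proof}

\section{Homotopy self-equivalences}\label{sec:self}

The key step in Theorem B is the following vanishing result.

\begin{proposition}\label{prop:vanish}
If $f$ is an orientation-preserving self-equivalence of $M_r$ which induces the identity on $\pi$, then $\delta_c(f)=0$.
\end{proposition}

Let $C$ be the chain complex of the universal cover of $M_r$. By Proposition \ref{prop:pitwo}(1), there is an exact triangle
$$\pi_2(M_r)[2]\xrightarrow{\ \iota\ }C\to\Z$$
in the derived category of $\La$, where $\pi_2(M_r)=P_\La\oplus J\oplus H(\La^r)$. The chain map induced by $f$ commutes with the augmentation. Hence
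\begin{equation}\label{eq:factor}
f-1\simeq\iota u\qquad\text{for some }u\in H^2(M_r;\pi_2(M_r)).
\end{equation}
Since $J$ is the radical, $f$ induces an isometry $a$ of $P_\La\oplus H(\La^r)$. By Proposition \ref{prop:pitwo}(2), the restriction of $\iota$ to the free module $J$ becomes null-homotopic over $\Z[G]$.

\begin{proof}[The proof of Proposition \ref{prop:vanish} in case \textup{(II)}]
The last generator of $G$ acts on $A_0$ by $-1$, so $\Z\otimes^{\mathbf L}_{\Z[G]}A_0=0$. Therefore
$$P[2]\otimes^{\mathbf L}_{\Z[G]}A_0\simeq C_*(U_0;A_0).$$
The left side has no homology below degree two, and the right side is a free complex of dimension two. So both reduce to a projective summand $F_0\subset A_0^b$ in degree two. By \eqref{eq:definite}, the form on $F_0$ is negative definite at each point of $T$.

Put $F=F_0\oplus H(A_0^r)$ and $F_A=F\otimes_{A_0}A$. Then $F_A$ is a non-singular hermitian bundle, with a trivial maximal positive subbundle $F_+$ of rank $r$. Non-singularity gives an orthogonal splitting of Poincar\'e complexes
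$$C\otimes_\La A\simeq F_A[2]\oplus C'.$$
The map $f$ preserves the first summand and acts on it by $a$. By \eqref{eq:factor}, it induces the identity on the quotient $C'$. Since $f$ is an isometry, it is homotopic to $a\oplus\id$. Lemma \ref{lem:torus} and \eqref{eq:sign} now give
$$\pm\sign\sigma(E_f)=[a_+]-[a_-]=2[a_+]-[a]\in K^1(T),$$
where $[a]$ is the class of $a$ as a bundle automorphism.

The automorphism $a$ is defined over $A_0$. By the Bass--Heller--Swan theorem, $K_1(A_0)=\C^\times\times\Z^n$, so the Chern character of $[a]$ lies in $H^1(T;\Q)$. The class $[a_+]$ is given by a map $T\to U(r)$, so its Chern character vanishes above degree $2r-1$. Since $n=2r+1$, neither term contributes in degree $n$. Hence $\delta_c(f)=0$.
\end{proof}

In case (I) we must also control the degree of $E_f\to BG$. Here we use integrality together with definiteness.

\begin{proof}[The proof of Proposition \ref{prop:vanish} in case \textup{(I)}]
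Now $r=0$. Write $u=u'+u''$, with $u'\in H^2(M;P_\La)$ and $u''\in H^2(M;J)$. By Proposition \ref{prop:pitwo}(3), the Poincar\'e dual of $u'$ is the image of a class
$$z+z'\in H_2(U;P_\La)=H_2(U_0;P_\La)\oplus\big(H_2(X)\otimes_\Z P_\La\big).$$
We claim that $z=0$.

Regard the cellular cycle $z$ as a $b\times b$ matrix over $\La$. Its columns lie in $P_\La$, and the cycle condition says that the columns of $z^*$ also lie in $P_\La$. The class $z'$ has zero intersection with $\pi_2(M)$. Hence $a(v)=v+z\lambda v$ for $v\in P_\La$. Put
$$w=z+z^*+z^*\lambda z.$$
Since $a$ is an isometry and $\lambda$ is hermitian on $P_\La$, we obtain
$$(\lambda v')^*\,w\,\lambda v=0\qquad\text{for all }v,v'\in P_\La.$$
The columns of $w$ and of $w^*$ lie in $P_\La$, where the form is definite. Varying $v'$ gives $w\lambda v=0$, and then varying $v$ gives $w=0$.

For a matrix over $\La$, let $\tau$ denote the coefficient of $1\in\pi$ in its trace. Let $\|z\|^2$ be the sum of the squares of all the integer coefficients in $z$. Integrality gives $\tau(z)\leq\|z\|^2$. Applying \eqref{eq:definite} to the columns of $z$, with $\mathcal H=\ell^2(\pi)$, gives $\tau(z^*\lambda z)\leq-3\|z\|^2$. Therefore
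$$0=\tau(w)\leq2\|z\|^2-3\|z\|^2,$$
and $z=0$ as claimed.

It follows that $u'$ factors through the cohomology classes dual to elements of $H_2(X)$. These classes vanish over $\Z[G]$, by Proposition \ref{prop:pitwo}(2). The term $\iota u''$ also vanishes over $\Z[G]$. By \eqref{eq:factor}, the map $f$ is chain homotopic to the identity on $C_G:=C\otimes_\La\Z[G]$. Lemma \ref{lem:torus} now gives $\ell(\sigma(E_f))=0$.

Finally, $C_*(E_f;\Z[G])$ is the cone of $1-f$, so it is equivalent to $C_G\oplus C_G[1]$. The map $H_5(E_f)\to H_5(G)$ is induced by the augmentation of this complex, after applying $-\otimes^{\mathbf L}_{\Z[G]}\Z$. The augmentation is zero on $C_G[1]$ for degree reasons, and the summand $C_G$ contributes $H_5(M)=0$. Thus $E_f\to BG$ has degree zero, and $\delta_c(f)=0$.
\end{proof}

It remains to allow for automorphisms of $\pi$ and for changes of orientation.

\begin{proof}[The proof of Theorem B]
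The group $\pi$ has the required properties by Proposition \ref{prop:group}. The manifolds $M^j$ are oriented homotopy equivalent, and simple homotopy equivalent because $\Wh(\pi)=0$. By Theorem A they become smoothly $s$-cobordant after stabilization. Hence they are stably diffeomorphic (this also follows from \cite{Davis}).

Let $\cE$ be the group of homotopy classes of self-equivalences of $M_r$, and let $O$ be its image in the finite group $\Out(\pi)$. Each $\alpha\in O$ gives a reference map $c\alpha\colon M_r\to BG$. For a homotopy equivalence $g$ with target $M_r$, put
$$\delta(g)=\big(\delta_{c\alpha}(g)\big)_{\alpha\in O}\in\mathbb R^O.$$
By Lemma \ref{lem:delta}(1), the formula
$$(f\cdot v)_\alpha=\delta_{c\alpha}(f)+\deg(f)\,v_{\alpha f_*}$$
defines an action of $\cE$ on $\mathbb R^O$ by Euclidean isometries, and $\delta(fg)=f\cdot\delta(g)$.

Let $\cE_0$ be the kernel of $\cE\to O\times\{\pm1\}$. Proposition \ref{prop:vanish} says that $\delta_c$ vanishes on $\cE_0$. For $f\in\cE$ and $f_0\in\cE_0$, apply $\delta_c$ to the identity $ff_0=(ff_0f^{-1})f$. This gives $\delta_{cf}(f_0)=0$. So $\cE_0$ acts trivially, and the action factors through a finite group. It therefore has a fixed point, and every orbit lies on a round sphere.

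By Lemma \ref{lem:delta}(3), we have $\delta(g_j)=jv$ for a fixed vector $v$. Its coordinate at $1\in O$ is $\ell(\operatorname{sym}x)\neq0$. So the points $\delta(g_j)$ are distinct and collinear, and each orbit contains at most two of them.

Suppose that $M^i_r$ and $M^j_r$ are $h$-cobordant, with induced homotopy equivalence $e\colon M^i_r\to M^j_r$. Put $f=g_j\,e\,g_i^{-1}\in\cE$. By Lemma \ref{lem:delta}(1) and (2),
$$f\cdot\delta(g_i)=\delta(g_je)=\delta(g_j).$$
Each $h$-cobordism class thus contains $M^j_r$ for at most two of the $2m-1$ values of $j$. We can therefore select $N^1,\dots,N^m$ from the $M^j$ as required.
\end{proof}

\begin{remark}
For the groups in case (II), Theorem A gives the correct order of magnitude. Since $B\pi$ is obtained from $BG$ by attaching cells of dimension at most four, $H_5(G;\bL/\bL_\bullet)\to H_5(\pi;\bL/\bL_\bullet)$ is onto. These groups are the cokernels of $A_5^\bullet$, so $\sr_\bullet(\pi)\leq\sr_\bullet(G)$. With the estimate $\sr(\Z^d)\leq d+3$ quoted in \cite[Remark 4.6]{Ham}, we get
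$$d/2\leq\sr_\bullet(\pi)\leq d+3,$$
and the optimal number of stabilizations for $\pi$ lies in the same range. We do not know whether that number is always bounded by a function of $\cd\pi$.
\end{remark}

\end{document}
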